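\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{probl}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\alphabal}{\alpha_{\mathrm{bal}}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\GAP}{\textup{GAP}}
\newcommand{\SEP}{\textup{GAP-SEP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}

\title{Optimal inapproximability for bicliques and biindependent pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

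\begin{document}
\maketitle

\begin{abstract}
Laurent, Polak and Vargas proved NP-completeness of testing whether a bipartite graph $G$ satisfies $\alphabal(G)=\alpha(G)$, where $\alphabal(G)$ is the largest size of a balanced independent set. We show that, for every $\eps>0$, it is NP-hard even to distinguish $\alphabal(G)\ge(1-\eps)\alpha(G)$ from $\alphabal(G)\le\eps\alpha(G)$. We deduce that maximum balanced biclique, maximum edge biclique and Vallentin's parameter $h(G)$ are NP-hard to approximate within the factor $n^{1-\eps}$. This optimal exponent was previously known only under strengthenings of the Unique Games Conjecture. We also determine exactly which gaps between constant densities of biindependent pairs are hard. The proof has two parts: a combinatorial reduction that turns any constant gap into the optimal one, and a constant gap obtained from a probabilistically checkable proof whose entries have bounded degree along the steps of an expander.
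\end{abstract}

\section{Introduction}

Let $G=(V_1\cup V_2,E)$ be a bipartite graph. Sets $A\subseteq V_1$ and $B\subseteq V_2$ form a \emph{bipartite biindependent pair} when no edge runs between them. The largest value of $|A|+|B|$ is the stability number $\alpha(G)$, which matching techniques find in polynomial time. Laurent, Polak and Vargas \cite{LPV} study three variants in which both sets have to be large:
\[
g(G):=\max |A|\cdot|B|,\qquad h(G):=\max\frac{|A|\cdot|B|}{|A|+|B|},\qquad \alphabal(G):=\max\{|A|+|B|:\ |A|=|B|\},
\]
the maxima being over all such pairs. Exchanging edges and non-edges between $V_1$ and $V_2$ turns these pairs into bicliques. So computing $\alphabal(G)$ is the \emph{maximum balanced biclique} problem, and computing $g(G)$ is the \emph{maximum edge biclique} problem.

Peeters \cite{Peeters} proved that $g(G)$ is NP-hard. The main complexity theorem of \cite{LPV} (Theorem~2.1 there) states that testing the equality $\alphabal(G)=\alpha(G)$ is NP-complete, and it implies that $h(G)$ is NP-hard as well. These results concern exact computation. We replace them by optimal results on approximation.

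\subsection*{Complexity results.}

All our reductions are deterministic and run in polynomial time.

\begin{theorem}\label{thm:main}
Fix $0<\eps<1/2$, and let $G$ range over bipartite graphs with $|V_1|=|V_2|=n$.
\begin{description}
\item[(i)] It is NP-hard to distinguish $\alphabal(G)\ge(1-\eps)\alpha(G)$ from $\alphabal(G)\le\eps\alpha(G)$, even if $G$ has a perfect matching.
\item[(ii)] It is NP-hard to distinguish $\alphabal(G)\ge 2n^{1-\eps}$ from $\alphabal(G)\le 2n^{\eps}$.
\item[(iii)] Each of $\alphabal(G)$, $g(G)$ and $h(G)$ is NP-hard to approximate within the factor $n^{1-\eps}$.
\end{description}
\end{theorem}

The exponent in (iii) is best possible, since pairs with $|A|=1$ approximate all three parameters within the factor $n$. Replacing $1-\eps$ by $1$ in (i) makes the problem for graphs with a perfect matching easy (Remark~\ref{rem:exact}).

Part (i) belongs to a complete classification. Call a bipartite biindependent pair $(A,B)$ an \emph{$(a,b)$-pair} if $|A|\ge a|V_1|$ and $|B|\ge b|V_2|$.

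\begin{probl}[$\GAP(a,b;a',b')$]
Given a bipartite graph, answer yes if it has an $(a,b)$-pair, and no if it has no $(a',b')$-pair.
\end{probl}

\begin{theorem}\label{thm:dichotomy}
Let $0<a'\le a<1$ and $0<b'\le b<1$ be rational. Then $\GAP(a,b;a',b')$ is NP-hard if
\[
\frac{a-a'}{1-a'}+\frac{b-b'}{1-b'}<1,
\]
and it is solvable in polynomial time otherwise.
\end{theorem}

\subsection*{Biindependent pairs in arbitrary graphs.}

Both theorems come from a statement about graphs that need not be bipartite.

\begin{probl}[$\SEP(\eps)$]
Given a graph $H$ on $n$ vertices, answer yes if one can delete at most $\eps n$ vertices so that each remaining component has at most $\eps n$ vertices, and no if any two disjoint sets of at least $\eps n$ vertices are joined by an edge.
\end{probl}

\begin{theorem}\label{thm:sep}
$\SEP(\eps)$ is NP-hard for every $0<\eps\le1/4$.
\end{theorem}

We prove Theorem~\ref{thm:sep} through the two reductions
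\begin{equation}\label{eq:chain}
\text{3-COLORING}\ \le_P\ \GAP(a,b;\kappa a,\kappa b)\ \le_P\ \SEP(\eps).
\end{equation}
The first holds for \emph{some} constants $a,b,\kappa\in(0,1)$ (Theorem~\ref{thm:base}). The second holds for \emph{all} such constants (Theorem~\ref{thm:amp}).

\subsection*{Earlier work.}

Feige \cite{Feige} and Khot \cite{Khot} ruled out a factor $n^{c}$ for balanced bicliques, for some small $c>0$. Feige assumed that random 3-SAT is hard to refute, and Khot that NP has no randomized subexponential algorithms. Amb\"uhl, Mastrolilli and Svensson \cite{AMS} treated edge bicliques under Khot's assumption. The factor $n^{1-\eps}$ was obtained by Bhangale et al.\ \cite{BGHKK} from a variant of the Unique Games Conjecture due to Bansal and Khot \cite{BK}, and by Manurangsi \cite{Man18} from the Small Set Expansion Hypothesis. Both hypotheses involve an expansion requirement beyond the Unique Games Conjecture, and both reductions are randomized. In May 2026, NP-hardness for balanced bicliques was still recorded as open for every constant factor \cite{Man26}.

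Since then, a preprint of OpenAI \cite{OAcut} has given constant-factor hardness for uniform sparsest cut. Building on it, Bonnet \cite{Bonnet} obtains constant-factor hardness for minimum bisection and treewidth, and Rashkovits \cite{Rash} obtains a constant gap for densest $k$-subgraph with bounded degrees and $k=n/2$ (see also the result of Czupor cited there). Through the vertex-edge incidence graph, the latter offers another route to a constant gap for bicliques. The usual graph products turn such a gap only into a small power of $n$; Theorem~\ref{thm:amp} is what gives the optimal gap. Our proofs use none of these recent hardness results.

\subsection*{The main ideas and their sources.}

The central step of the second reduction in (\ref{eq:chain}) views a set of tuples as a monotone property. Either extra random elements quickly make the property likely, or a few well-chosen elements increase its probability, and in a no-instance the neighborhood of a random vertex contains such elements. This alternative is the theme of the threshold theorems of Friedgut and Bourgain \cite{Friedgut}. We prove the version we need by a martingale argument. A related comparison of first and second moments of derivatives appears in \cite{OAvc}.

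The first reduction follows Khot's idea \cite{Khot} of querying a few nearly independent positions whose values obey a linear relation. He obtains such relations from polynomials of constant degree, at the price of superpolynomial size. We obtain them from a determinant that has bounded degree along the steps of an expander. This is inspired by Mao's use of maximal minors that are affine along many directions \cite{Mao}. The expander is generated by the subgroups of Kaufman and Oppenheim \cite{KO}. The verifier uses the low-degree test of \cite{ALMSS} and the set-multilinear encoding of lines of Amireddy et al.\ \cite{ABSSW}.

\subsection*{Organization of the paper.}

Section~\ref{sec:amp} gives the second reduction in (\ref{eq:chain}). Section~\ref{sec:base} derives the first one from a special proof system, which we construct in Section~\ref{sec:pcp}. Theorems~\ref{thm:main} and~\ref{thm:dichotomy} are deduced in Section~\ref{sec:final}, and Section~\ref{sec:concl} contains some further consequences and questions. An eigenvalue estimate is postponed to Appendix~\ref{app:exp}.

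\subsection*{Some notation and preliminaries.}

The \emph{density} $\dens(A)$ of a subset $A$ of a finite set $V$ is $|A|/|V|$. A \emph{section} of a set $\cB\subseteq V^k$ is a subset of $V^{k-i}$ obtained by fixing the values of $i$ coordinates. We write $N(u)$ for the neighborhood of a vertex $u$. Random choices are uniform and independent unless stated otherwise, and the constants in our gap problems are rational. Replacing every vertex on one side of a bipartite graph by the same number of copies does not affect the existence of $(a,b)$-pairs.

We often use the following reformulation. If $G$ has no $(a,b)$-pair and $B\subseteq V_2$ has density at least $b$, then a random $u\in V_1$ satisfies $N(u)\cap B=\emptyset$ with probability less than $a$.

\section{Amplifying a constant gap.}\label{sec:amp}

\begin{theorem}\label{thm:amp}
For all $a,b,\kappa\in(0,1)$ and $0<\eps\le 1/4$ we have $\GAP(a,b;\kappa a,\kappa b)\le_P\SEP(\eps)$.
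\end{theorem}

The theorem is the composition of the three lemmas below: given $\eps$, take $\beta,\delta$ from Lemma~\ref{lem:step3}, then $\eta$ from Lemma~\ref{lem:step2}, and then $\mu$ from Lemma~\ref{lem:step1}. In each proof $G=(V_1\cup V_2,E)$ is the input, and the new vertices are tuples of constant length. The first lemma brings one of the two densities close to~$1$.

\begin{lemma}\label{lem:step1}
For all $a,b,\kappa,\eta\in(0,1)$ there is $0<\mu\le\eta$ such that
\[
\GAP(a,b;\kappa a,\kappa b)\le_P\GAP(1-\eta,\mu;\eta,\eta\mu).
\]
\end{lemma}

\begin{proof}
We begin with the usual graph product (cf.\ \cite{Feige,Khot}). Join a tuple in $V_1^t$ to a tuple in $V_2^t$ if some entry of the first is adjacent to some entry of the second. Every biindependent pair of the product lies in $(A^t,B^t)$ for a biindependent pair $(A,B)$ of $G$, and all these pairs $(A^t,B^t)$ are biindependent. This replaces $a,b,\kappa$ by their $t$-th powers, so we may assume $\kappa(1+\ln(1/\eta))<\eta$.

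Set $p:=\lceil\ln(1/\eta)/a\rceil$. Then $(1-a)^p\le\eta$ and $p\kappa a<\eta$. Choose $k>p$ so large that
\begin{equation}\label{eq:k}
\mu:=b^k\le\eta\qquad\text{and}\qquad\big(\eta\mu/(2k)^p\big)^{1/(k-p)}\ge\kappa b.
\end{equation}
This is possible because the last root tends to $b$. Join $u\in V_1^p$ to $v\in V_2^k$ if \emph{every} entry of $u$ has a neighbor among the entries of $v$.

If $(A,B)$ is an $(a,b)$-pair, then the tuples with an entry in $A$, together with $B^k$, form a $(1-\eta,\mu)$-pair.

Now assume $G$ has no $(\kappa a,\kappa b)$-pair, and let $\cB_0\subseteq V_2^k$ have density at least $\eta\mu$. We draw $u_1,\dots,u_p$ one at a time. Suppose that, for some $i<p$, we have fixed $i$ coordinates to neighbors of $u_1,\dots,u_i$ so that the resulting section $\cB_i$ has density at least $\eta\mu/(2k)^i$. Call a value \emph{popular} for a free coordinate if fixing it leaves a section of density at least $\dens(\cB_i)/(2k)$. At least half of the tuples in $\cB_i$ have only popular entries. By (\ref{eq:k}), the popular values of some coordinate therefore have density at least $\kappa b$. Except with probability $\kappa a$, one of them is adjacent to $u_{i+1}$, and fixing it gives $\cB_{i+1}$. Hence $u$ has no neighbor in $\cB_0$ with probability at most $p\kappa a<\eta$.
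\end{proof}

In Lemma~\ref{lem:step1} the density $\mu$ is far smaller than the loss $\eta$ on the other side. The next lemma makes these two quantities comparable, and it allows the densities in the no-case to be arbitrarily small.

\begin{lemma}\label{lem:step2}
For all $0<\beta\le1/8$ and $0<\delta<1$ there is $\eta>0$ such that, for all $0<\mu\le\eta$,
\[
\GAP(1-\eta,\mu;\eta,\eta\mu)\le_P\GAP(1-7\beta,\beta;\delta,\delta).
\]
\end{lemma}

\begin{proof}
Set
\[
\tau:=\delta^2/40,\qquad L:=\lceil17/(\delta\tau)\rceil,\qquad \eta:=\min\{\tau,\beta/L\},\qquad M:=\lceil2\beta/\mu\rceil,
\]
and note that $2M\mu\le6\beta<1$. The new graph has sides $V_2^{2M}\times V_1^L$ and $V_2^M$. We join $(x,u)$ to $y$ if all entries of $y$ lie in
\[
\{x_1,\dots,x_{2M}\}\cup N(u_1)\cup\dots\cup N(u_L).
\]

Let $(A,B)$ be a $(1-\eta,\mu)$-pair. By copying vertices beforehand we may assume that $\mu|V_2|$ is an integer, and then that $\dens(B)=\mu$. The set $(V_2\setminus B)^{2M}\times A^L$ has density at least $1-2M\mu-L\eta\ge1-7\beta$. It has no edge to the tuples with an entry in $B$, whose density is at least $1-e^{-2\beta}\ge\beta$.

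Now assume $G$ has no $(\eta,\eta\mu)$-pair, and let $\cB\subseteq V_2^M$ have density at least $\delta$. For $X\subseteq V_2$, let $\varphi_j(X)$ be the probability that $X$, together with $j$ random elements of $V_2$, contains all entries of some member of $\cB$. This is nondecreasing in $j$ and in $X$, and $\varphi_M(\emptyset)\ge\delta$. Put $\Psi(X):=\frac1M\sum_{j=M}^{2M-1}\varphi_j(X)$. We claim that
\begin{equation}\label{eq:boost}
\varphi_{2M}(X)\le1-\delta/2\quad\Longrightarrow\quad\E_{u\in V_1}\Psi(X\cup N(u))\ge\Psi(X)+\tau/8.
\end{equation}

At least half of the integers $k\in\{M+1,\dots,2M\}$ satisfy $\varphi_k(X)-\varphi_{k-1}(X)\le2/M$. Fix such a $k$. Draw $x_1,\dots,x_k\in V_2$ and let $X_i:=X\cup\{x_1,\dots,x_i\}$. Then $Z_i:=\varphi_{k-i}(X_i)$ is a martingale with $\delta\le Z_0\le1-\delta/2$ and $Z_k\in\{0,1\}$. For $0\le i<k$ and $v\in V_2$ define
\[
D_i(v):=\varphi_{k-1-i}(X_i\cup\{v\})-\varphi_{k-1-i}(X_i)\in[0,1].
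\]
We have $Z_{i+1}-Z_i=D_i(x_{i+1})-\E_vD_i(v)$ and $\E D_i(x_{i+1})=\varphi_k(X)-\varphi_{k-1}(X)\le2/M$.

Let $T$ be the first $i<k$ for which $\{v:D_i(v)\ge\tau\}$ has density at least $\eta\mu$, and let $T:=k$ if there is none. For $i<T$ we have $\E_vD_i(v)^2\le\tau\,\E_vD_i(v)+\eta\mu$. Orthogonality of martingale increments gives
\[
\frac{\delta^2}4\Pr[T=k]\le\E(Z_T-Z_0)^2\le k\Big(\frac{2\tau}M+\eta\mu\Big)\le5\tau=\frac{\delta^2}8.
\]
So $T<k$ with probability at least $1/2$. In that case a random $u\in V_1$ has a neighbor $v$ with $D_T(v)\ge\tau$ with probability at least $1-\eta\ge1/2$. For fixed $u$, the sequence
\[
\varphi_{k-1-i}(X_i\cup N(u))-\varphi_{k-1-i}(X_i)\qquad(0\le i<k)
\]
is a nonnegative martingale. Stopping it at $\min\{T,k-1\}$ and averaging over $u$, we get $\E_u\varphi_{k-1}(X\cup N(u))\ge\varphi_{k-1}(X)+\tau/4$. Averaging over $k$ proves (\ref{eq:boost}).

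Finally, draw $u_1,\dots,u_L\in V_1$ and let $U_i:=N(u_1)\cup\dots\cup N(u_i)$. Suppose that $\varphi_{2M}(U_L)\le1-\delta/2$ with probability at least $\delta/2$. Then the same holds for every $U_i$ with $0\le i<L$, and (\ref{eq:boost}) gives $\E\Psi(U_L)\ge L\delta\tau/16>1$, which is impossible. Therefore $\E[1-\varphi_{2M}(U_L)]<\delta$. This expectation is the density of the vertices $(x,u)$ without a neighbor in $\cB$.
\end{proof}

The last step uses that two large subsets of $V_2^M$ are within Hamming distance $O(\sqrt M)$.

\begin{lemma}\label{lem:step3}
For every $0<\eps\le1/4$ there are $0<\beta\le1/8$ and $\delta>0$ such that
\[
\GAP(1-7\beta,\beta;\delta,\delta)\le_P\SEP(\eps).
\]
\end{lemma}

\begin{proof}
Set $M:=\lceil\ln(1/\eps)/\beta\rceil$ and $k:=\lceil6\sqrt M/\eps\rceil$, with $\beta$ so small that $k\le M$ and $7\beta k\le\eps$. Choose $\delta\le\beta$ with $2k\delta<\eps^32^{-M}/32$. We may assume $|V_2|\ge2$. For $u\in V_1^k$ write $N(u):=\bigcup_jN(u_j)$. The graph $H$ has vertex set $V_2^M\times V_1^k$, and distinct vertices $(x,u)$ and $(x',u')$ are adjacent if
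\[
x_i\in N(u')\ \text{ and }\ x_i'\in N(u)\qquad\text{whenever }x_i\ne x_i'.
\]

Let $(A,B)$ be a $(1-7\beta,\beta)$-pair. Delete the vertices with $u\notin A^k$, which have density at most $\eps$. Along a remaining edge, $x$ and $x'$ differ only at positions where both entries lie outside $B$. So the word obtained from $x$ by replacing all entries outside $B$ by a star is constant on each component. Each word occurs with probability at most $\max\{1-\beta,1/2\}^M\le\eps$. Thus $H$ is a yes-instance.

Now assume $G$ has no $(\delta,\delta)$-pair. For every $\cB\subseteq V_2^j$ we then have
\begin{equation}\label{eq:hit}
\dens(\cB)>j\delta\quad\Longrightarrow\quad\Pr\big[\cB\cap(N(u_1)\times\dots\times N(u_j))=\emptyset\big]\le j\delta.
\end{equation}
This follows by induction on $j$, since the values of the first coordinate whose section has density greater than $(j-1)\delta$ form a set of density at least $\delta$.

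Let $\cA,\cA'$ be disjoint sets of vertices of $H$, of density at least $\eps$. For $u\in V_1^k$, a $k$-set $I\subseteq[M]$ and $z\in V_2^{[M]\setminus I}$, let $\cA(u,z)\subseteq V_2^I$ be the section of the fiber $\{x:(x,u)\in\cA\}$ at $z$. Define $\cA'(u,z)$ likewise. Call such a section \emph{large} if its density is at least $\eps2^{-M}/4$. We claim that, for random $u,u',I,z$,
\begin{equation}\label{eq:large}
\Pr[\cA(u,z)\text{ and }\cA'(u',z)\text{ are large}]\ge\eps^32^{-M}/32.
\end{equation}
With probability at least $\eps^2/4$, the fibers of $\cA$ over $u$ and of $\cA'$ over $u'$ both have density at least $\eps/2$. Fix such $u,u'$. Remove from the two fibers all points that lie, for some $I$, in a section that is not large. This leaves sets $X,X'\subseteq V_2^M$ of density at least $\eps/4$. The Hamming distance $d(x,X')$ of a random $x$ has variance at most $M$, by the Efron--Stein inequality. Its variance is also at least $k^2\dens(X')\Pr[d(x,X')\ge k]$, so $\Pr[d(x,X')\ge k]\le\eps/9$. Hence, with probability at least $\eps/8$, the point $x$ lies in $X$ and agrees with a point of $X'$ outside some $k$-set $I$. There are at most $2^M$ sets $I$, so (\ref{eq:large}) follows.

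By (\ref{eq:hit}), the probability that $\cA(u,z)$ is large but misses $\prod_jN(u_j')$ is at most $k\delta$. The same holds for $\cA'(u',z)$ and $\prod_jN(u_j)$. By (\ref{eq:large}) and the choice of $\delta$, both intersections are nonempty for some $u,u',I,z$. This gives an edge between $\cA$ and $\cA'$.
\end{proof}

\section{A constant gap from tame proofs.}\label{sec:base}

\begin{theorem}\label{thm:base}
There are $a,b,\kappa\in(0,1)$ such that $\textup{3-COLORING}\le_P\GAP(a,b;\kappa a,\kappa b)$.
\end{theorem}

Together with Theorem~\ref{thm:amp}, this proves Theorem~\ref{thm:sep}. We first describe the proof system from which the reduction starts.

\subsection{Tame labelings.}

Let $q=2^\ell$, let $p,D\in\N$, and set $\Omega:=\F_q^p$. For $0\le\nu<\ell$, let $\cP_\nu$ be the $\F_q$-span of the functions $s\mapsto P(s)P'(s)^{2^\nu}$ on $\Omega$, where $P,P'$ are polynomials over $\F_q$ of degree at most $D$. Then
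\begin{equation}\label{eq:code}
\dim\cP_\nu\le k_0:=\binom{p+D}{D}^2,\qquad\Pr_{s\in\Omega}[f(s)=0]\le\frac{2D}{\sqrt q}\quad\text{for }0\ne f\in\cP_\nu.
\end{equation}
The second bound is the Schwartz--Zippel lemma, since $f$ (for $\nu\le\ell/2$) or $f^{2^{\ell-\nu}}$ (for $\nu>\ell/2$) is given by a polynomial of degree at most $2D\sqrt q$.

\begin{definition}
A \emph{proof system} with $k$ queries consists of the following data.
\begin{description}
\item[(i)] A finite set $R$, with a permutation $r\mapsto r\cdot s$ for each $s\in\Omega$.
\item[(ii)] A space $\Sigma=\F_q^N$, with a \emph{type} $\nu\in\{0,\dots,\ell-1\}$ for each coordinate. We equip $\Sigma$ with the form $\langle z,y\rangle:=\operatorname{Tr}_{\F_q/\F_2}(\sum_iz_iy_i)$.
\item[(iii)] A \emph{verifier}, which maps a random seed to queries $(r_1,z_1),\dots,(r_k,z_k)\in R\times\Sigma$ and a predicate on $\F_2^k$. It accepts a \emph{labeling} $Y:R\to\Sigma$ if the bits $\langle z_i,Y(r_i)\rangle$ satisfy the predicate.
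\end{description}
Let $\cC$ be the space of functions $\Omega\to\Sigma$ whose coordinates of type $\nu$ lie in $\cP_\nu$, for each $\nu$. A labeling $Y$ is \emph{tame} if $s\mapsto Y(r\cdot s)$ belongs to $\cC$ for every $r\in R$.
\end{definition}

\begin{theorem}\label{thm:pcp}
There are absolute constants $p,D,k,C\in\N$ and $\delta_0>0$ with the following property. For every sufficiently large fixed $q=2^\ell$, one can compute from a graph $\Gamma$ in polynomial time a proof system with $k$ queries, with $R\times\Sigma$ and all seeds listed explicitly, such that:
\begin{description}
\item[(P1)] $\E_r(\E_s\varphi(r\cdot s))^2\le\frac Cq\E_r\varphi(r)^2$ for every real function $\varphi$ on $R$ with mean zero;
\item[(P2)] each $r_i$ is within total variation distance $1/q$ of the uniform distribution on $R$;
\item[(P3)] if $\Gamma$ is $3$-colorable, then some tame labeling $Y:R\to\Sigma\setminus\{0\}$ is always accepted;
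\item[(P4)] otherwise, every labeling is accepted with probability at most $1-\delta_0$.
\end{description}
\end{theorem}

We prove this in Section~\ref{sec:pcp}. It is essential that the constants do not depend on $q$. In the rest of this section, $o(1)$ denotes a quantity that tends to $0$ as $q\to\infty$, uniformly in all other data.

\subsection{The reduction.}

Set
\[
d:=2k_0+1,\qquad\zeta:=\frac1{8d^2},\qquad\theta:=\frac{\zeta}{100dk},\qquad a:=2^{1-d},\qquad b:=\frac{1-\theta}2+\theta8^{-k}.
\]
We call the elements of $R\times\Sigma$ \emph{points}. Every vertex of the bipartite graph $G$ carries some points, and we describe the two sides by random experiments.

\begin{description}
\item[$V_1$:] Choose $r\in R$ and $s_1,\dots,s_d\in\Omega$. Choose $(z_1,\dots,z_d)$ in the subspace of $\Sigma^d$ defined by $\sum_i\langle z_i,y(s_i)\rangle=0$ for all $y\in\cC$. The vertex carries the points $(r\cdot s_i,z_i)$ for $i\in[d]$.
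\item[$V_2$:] With probability $1-\theta$, the vertex carries a single random point. With probability $\theta$, choose a seed, with queries $(r_i,z_i)$, and choose $c_i\in\F_2$ and $w_i,w_i'\in\Sigma$ for $i\in[k]$. The vertex then carries the points
\[
(r_i,w_i),\qquad(r_i,w_i'),\qquad(r_i,z_i+w_i+c_iw_i')\qquad(i\in[k]),
\]
and it is called \emph{rejecting} if $(c_1,\dots,c_k)$ violates the predicate.
\end{description}
All probabilities have a common denominator of polynomial size, so we realize them by taking copies of the outcomes. A vertex of $V_1$ is adjacent to a vertex of $V_2$ if they share a point or if the latter is rejecting.

For a set $S$ of points, let $\lambda_1(S)$ be the density of the vertices of $V_1$ with all points in $S$. Let $\lambda_2(S)$ be the density in $V_2$ of the non-rejecting vertices with no point in $S$. These two sets of vertices form a biindependent pair. For $Y:R\to\Sigma\setminus\{0\}$ put $S_Y:=\{(r,z):\langle z,Y(r)\rangle=0\}$, a set of density $1/2$. The three points attached to query $i$ all avoid $S_Y$ exactly when $\langle w_i,Y(r_i)\rangle=\langle w_i',Y(r_i)\rangle=1$ and $c_i=\langle z_i,Y(r_i)\rangle$. Hence
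\begin{equation}\label{eq:lambda2}
\lambda_2(S_Y)=\frac{1-\theta}2+\theta8^{-k}\Pr[Y\text{ is accepted}].
\end{equation}
The role of $V_1$ is to force $S$ to be close to a set $S_Y$.

\begin{lemma}\label{lem:stable}
Let $S$ be a set of points, of density $(1+u)/2$. There is $Y:R\to\Sigma\setminus\{0\}$ such that $\xi:=\dens(S\triangle S_Y)$ satisfies
\[
2^d\lambda_1(S)\le(1+u)^d+1-\zeta\xi/3+o(1).
\]
\end{lemma}

\begin{proof}
Let $f_r(z):=2$ if $(r,z)\in S$ and $f_r(z):=0$ otherwise, and let $\widehat f_r(y):=\E_zf_r(z)(-1)^{\langle z,y\rangle}$. Parseval's identity, applied to $f_r-1$ and to $f_r$, gives
\[
\sum_{y\ne0}\widehat f_r(y)^2\le1,\qquad\sum_y\widehat f_r(y)^2\le4.
\]
Choose $Y(r)\ne0$ to maximize $\rho(r):=|\widehat f_r(Y(r))|$. Let $\sigma(r)$ be the sign of $\widehat f_r(Y(r))$ if $\rho(r)\ge1-\zeta$, and let $\sigma(r):=0$ otherwise. The sets $S$ and $S_Y$ differ on a fraction $(1-\widehat f_r(Y(r)))/2$ of $\{r\}\times\Sigma$, so
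\begin{equation}\label{eq:xi}
\xi\le\tfrac12\E[1-\rho]+\Pr[\sigma\ne1].
\end{equation}
By (P1), every $\varphi:R\to[-2,2]$ satisfies
\begin{equation}\label{eq:mix}
\E\prod_{i=1}^d\varphi(r\cdot s_i)=\E_r\big(\E_s\varphi(r\cdot s)\big)^d=(\E\varphi)^d+o(1).
\end{equation}

Call a tuple of elements of $\Omega$ \emph{generic} if each $y\in\cC$ is determined by its values at any $k_0$ of the entries. By (\ref{eq:code}), requiring a zero at a random element lowers the dimension of a nonzero subspace of $\cP_\nu$, except with probability $2D/\sqrt q$. So $(s_1,\dots,s_d)$ fails to be generic with probability at most $2^d\ell k_0\cdot2D/\sqrt q=o(1)$.

Fix $r$ and a generic tuple, and write $\widehat f_i:=\widehat f_{r\cdot s_i}$. Fourier expansion gives
\begin{equation}\label{eq:fourier}
2^d\Pr_z[(r\cdot s_i,z_i)\in S\text{ for all }i]=\sum_{y\in\cC}\prod_{i=1}^d\widehat f_i(y(s_i)).
\end{equation}
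Let $\cC^*$ be the set of $y\in\cC$ that vanish at none of $s_1,\dots,s_d$. For $j\in[d]$, split $[d]\setminus\{j\}$ into two sets of size $k_0$. The values on either set determine $y$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\sum_{y\in\cC}\prod_{i\ne j}|\widehat f_i(y(s_i))|\le2^{d-1},\qquad\sum_{y\in\cC^*}\prod_{i\ne j}|\widehat f_i(y(s_i))|\le1.
\end{equation}

We split the sum in (\ref{eq:fourier}) into three parts. The term $y=0$ contributes $(1+u)^d+o(1)$ on average, by (\ref{eq:mix}). Next consider the terms with $y\ne0$ and $y(s_j)=0$ for some $j$. The first bound in (\ref{eq:cs}) only needs $(s_i)_{i\ne j}$ to be generic. Given these entries, a fixed $y\ne0$ vanishes at $s_j$ with probability at most $2D/\sqrt q$. So these terms contribute at most $d2^d\cdot2D/\sqrt q=o(1)$ on average. Let $T$ be the sum over $\cC^*$, and put $T:=0$ for tuples that are not generic. We have shown that
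\begin{equation}\label{eq:T}
2^d\lambda_1(S)\le(1+u)^d+\E T+o(1).
\end{equation}

By (\ref{eq:cs}) we have $T\le\rho(r\cdot s_j)$ for every $j$, and thus $\E[1-\rho]\le\E[1-T]$. Put $\pi:=\prod_i\sigma(r\cdot s_i)$. If $\pi=0$, then $T\le1-\zeta$. If $\pi=-1$, then the term with $y(s_i)=Y(r\cdot s_i)$ for all $i$, if present, is negative. Every other term of $T$ then has a factor of absolute value at most $\sqrt{2\zeta}$, so $T\le d\sqrt{2\zeta}=1/2$ by (\ref{eq:cs}). In all cases $1-T\ge\zeta(1-\pi)/2$. Since $d$ is odd, (\ref{eq:mix}) gives $\E\pi\le\Pr[\sigma=1]+o(1)$. Therefore $\Pr[\sigma\ne1]\le\frac2\zeta\E[1-T]+o(1)$. Now (\ref{eq:xi}) yields $\xi\le\frac3\zeta\E[1-T]+o(1)$, and the lemma follows from (\ref{eq:T}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:base}]
We take $\kappa:=1-1/q$ for a large constant $q$.

Suppose $\Gamma$ is $3$-colorable, and take $Y$ from (P3). Then $\lambda_2(S_Y)=b$ by (\ref{eq:lambda2}). Since $Y$ is tame, the $d$ linear forms $\langle z_i,Y(r\cdot s_i)\rangle$ sum to zero on the subspace from which $(z_1,\dots,z_d)$ is drawn. They all vanish with probability at least $2^{1-d}$, so $\lambda_1(S_Y)\ge a$. Thus $G$ has an $(a,b)$-pair.

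Suppose $\Gamma$ is not $3$-colorable but $G$ has a $(\kappa a,\kappa b)$-pair $(A,B)$. Let $S$ be the set of points carried by the vertices of $A$. Then $\lambda_1(S)\ge a-o(1)$ and $\lambda_2(S)\ge b-o(1)$. Take $u,Y,\xi$ as in Lemma~\ref{lem:stable}. By (P2), each of the $3k$ points attached to the queries lies in $S\triangle S_Y$ with probability at most $\xi+o(1)$. With (P4) this gives
\[
\lambda_2(S)\le(1-\theta)\frac{1-u}2+\theta\big(8^{-k}(1-\delta_0)+3k\xi\big)+o(1),
\]
and hence
\begin{equation}\label{eq:right}
(1-\theta)u/2+\theta8^{-k}\delta_0\le3k\theta\xi+o(1).
\end{equation}
In particular $u\le12k\theta\xi+o(1)\le1/d$, so $(1+u)^d-1\le2d\max\{u,0\}\le\zeta\xi/4+o(1)$. On the other hand, Lemma~\ref{lem:stable} gives $\zeta\xi/3\le(1+u)^d-1+o(1)$. So $\xi=o(1)$, and also $|u|\le2\xi=o(1)$. For large $q$ this contradicts (\ref{eq:right}).
\end{proof}

\section{Construction of the proof system.}\label{sec:pcp}

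We now prove Theorem~\ref{thm:pcp}, with
\[
c:=256,\qquad p:=2c,\qquad D:=4c^3,\qquad C:=32c.
\]
Fix $q=2^\ell\ge c$. Let $t$ be the least integer such that $\Gamma$ has at most $2^{tq^t}$ vertices, and set
\[
J:=q^t,\qquad m:=tJ,\qquad K:=\F_{q^{7t}},\qquad\Lambda:=[J]\times\{0,\dots,t-1\}.
\]
We call the $m$ elements of $\Lambda$ \emph{slots}. By adding isolated vertices we may assume that $t$ is as large as we wish in terms of $q$, and that $V(\Gamma)=\{0,1\}^\Lambda$. This increases the size only polynomially. Note that $|K|=J^7$ and that $|K|^J=2^{7\ell m}$ is polynomial in $|V(\Gamma)|$. In this section $o(1)$ refers to $t\to\infty$, and the constants in $O(\cdot)$ are absolute. Powers of vectors and matrices over $K$ are taken entrywise.

\subsection{An expander and a determinant.}

Choose $\omega_1,\dots,\omega_{2J}\in K$ that each generate $K$ over $\F_q$ and have distinct minimal polynomials. They exist because there are at least $J^7/(14t)$ monic irreducible polynomials of degree $7t$. Let $E_{a,b}$ denote the $c\times c$ matrix units, with indices modulo $c$, and let $Z$ be an indeterminate. For $s\in\Omega=\F_q^{2c}$ define
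\[
\gamma_s(Z):=\prod_{a=1}^c\big(I+(s_{2a-1}+s_{2a}Z)E_{a,a+1}\big)\in\mathrm{SL}_c(\F_q[Z]).
\]
Let $\cX:=(K^{192\times c})^{2J}$, and for $r=(r_j)\in\cX$ put $r\cdot s:=(r_j\gamma_s(\omega_j))_{j\in[2J]}$. Let $R\subseteq\cX$ consist of the tuples in which every matrix has rank $192$. It has density $1-o(1)$, and each $s$ permutes it.

\begin{lemma}\label{lem:exp}
Property \textup{(P1)} holds.
\end{lemma}

The proof is in Appendix~\ref{app:exp}. Say that a function $f:\cX\to K$ has \emph{order at most $n$} if, for every $r$, the function $s\mapsto f(r\cdot s)$ is given by a polynomial over $K$ of degree at most $n$. Such functions form a $K$-vector space. This space is closed under $f\mapsto f^q$, because $s$ has entries in $\F_q$. The order of a product is at most the sum of the orders, and each entry of $r$ has order at most $c$.

The next lemma provides exponentially many functions of bounded order. The elements $\omega_{ji}:=\omega_j^{q^i}$, for $(j,i)\in\Lambda$, are distinct. Given row vectors $v=(v_{ji})\in(K^c)^\Lambda$, define the $m\times m$ determinant
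\[
\Delta(v):=\det\big(v_{ji,a}\,\omega_{ji}^{\,n}\big),
\]
with rows indexed by $(j,i)\in\Lambda$ and columns by the pairs $(a,n)$ with $a\in[c]$ and $0\le n<m/c$.

\begin{lemma}\label{lem:det}
$\Delta$ is a nonzero multilinear form in the vectors $v_{ji}$. For any fixed row vectors $\lambda_{ji}\in K^{192}$, the function
\begin{equation}\label{eq:basic}
r\longmapsto\Delta\Big(\big((\lambda_{ji}r_j)^{q^i}\big)_{(j,i)\in\Lambda}\Big)
\end{equation}
has order at most $c^3$.
\end{lemma}

\begin{proof}
Multilinearity is clear. If each unit vector occurs $m/c$ times among the $v_{ji}$, then $\Delta(v)$ is a product of Vandermonde determinants, so it is nonzero.

Fix $r$ and let $v_{ji}:=(\lambda_{ji}r_j)^{q^i}$. Since $\gamma_s$ has coefficients in $\F_q$, replacing $r$ by $r\cdot s$ replaces $v_{ji}$ by $v_{ji}\gamma_s(\omega_{ji})$. Let $e_1,\dots,e_c$ be the unit column vectors, and let $\Xi_n$ be the exterior product over $K$ of the vectors $Z^{n'}e_a\in K[Z]^c$ with $n'<n$. The value of (\ref{eq:basic}) at $r\cdot s$ is the image of $\gamma_s\Xi_{m/c}$ under the $m$-th exterior power of the linear map $f\mapsto(v_{ji}f(\omega_{ji}))_{(j,i)}$. So it suffices to bound the degree of $\gamma_s\Xi_{m/c}$ in $s$.

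A factor $u=I+(s'+s''Z)E_{a,a+1}$ fixes $Z^{n'}e_b$ for $b\ne a+1$, and it adds $s'Z^{n'}e_a+s''Z^{n'+1}e_a$ to $Z^{n'}e_{a+1}$. In $u\Xi_n$ all added terms cancel against other factors, except for $s''Z^ne_a$. Thus $u\Xi_n$ is the exterior product of $\Xi_{n-1}$ with $c$ vectors of degree at most $1$ in $s$. Applying the $c$ factors of $\gamma_s$ in turn, we find that $\gamma_s\Xi_{m/c}$ is the exterior product of $\Xi_{m/c-c}$ with $c^2$ vectors, each of degree at most $c$ in $s$.
\end{proof}

\subsection{Polynomial identities for colorability.}

Let $I'$ be a finite set, and let $y\in(K^{I'\times c})^J$ be a tuple of matrices, with rows $y_{j,e}$ for $j\in[J]$ and $e\in I'$. For a word $e\in(I')^\Lambda$ and a function $\pi:(I')^\Lambda\to K$ put
\[
\Delta_e(y):=\Delta\Big(\big(y_{j,e_{ji}}^{\,q^i}\big)_{(j,i)\in\Lambda}\Big),\qquad\Phi_\pi(y):=\sum_e\pi_e\Delta_e(y).
\]
The powers $q^i$ let one matrix $y_j$ serve $t$ slots, which keeps the domain of polynomial size. Write $d_i:=1+q+\dots+q^{i-1}<q^i$. Then $\Delta_e$ is homogeneous of degree $d_t$ in each $y_j$.

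We use the row sets $I_0:=\{0,1\}^2$, $I_1=I_2:=\{0,1\}$ and $I_*:=I_0\times I_1\times I_2$. We write elements of $I_*$, and words over $I_*$, as $e=(e^{(0)},e^{(1)},e^{(2)})$. The adjacency matrix $A$ of $\Gamma$ is a function on $I_0^\Lambda$. Let $x=(x^{(0)},x^{(1)},x^{(2)})$ with $x^{(n)}\in(K^{I_*\times c})^J$, so that $x$ has $48$ rows for each $j$. We need three substitutions.
\begin{itemize}
\item $\sigma_1$ maps $(y^{(0)},y^{(1)},y^{(2)})$, where $y^{(n)}\in(K^{I_n\times c})^J$, to the $x$ with $x^{(n)}_{j,e}=y^{(n)}_{j,e^{(n)}}$.
\item $\sigma_2$ sets to zero the rows $x^{(n)}_{j,e}$ with $e^{(0)}\ne(e^{(1)},e^{(2)})$.
\item $\sigma_3$ maps $(x,\theta)$, where $\theta\in K^{t-1}$, to $(x,x^J,\theta)$.
\end{itemize}

Let $\pi$ be the characteristic function of an independent set of $\Gamma$. Define
\[
F:=\Phi_\pi,\qquad Q(x):=\sum_{e\in I_*^\Lambda}A_{e^{(0)}}\pi_{e^{(1)}}\pi_{e^{(2)}}\,\Delta_e(x^{(0)})\Delta_e(x^{(1)})\Delta_e(x^{(2)}).
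\]
For $1\le i<t$, let $Q_i(x,x')$ be obtained from this formula by using new variables $x'$ in place of $x$ in all slots $(j,i')$ with $i'\ge i$. It is homogeneous of degree $3Jd_i$ in $x$, and it is a polynomial in $(x')^{q^i}$. So there is a polynomial $T$ with
\begin{equation}\label{eq:defT}
T(x,(x')^J,\theta)=\sum_{i=1}^{t-1}\theta_i\,Q_i(x,x')^{q^{t-i}}.
\end{equation}
The degrees of $F$, $Q$ and $T$ are at most $6J^2+1$. These polynomials satisfy
\begin{align}
Q(\sigma_1(y^{(0)},y^{(1)},y^{(2)}))&=\Phi_A(y^{(0)})F(y^{(1)})F(y^{(2)}),\label{id1}\\
Q(\sigma_2(x))&=0,\label{id2}\\
T(\sigma_3(x,\theta))&=\textstyle\sum_i\theta_i\,Q(x)^{q^{t-i}},\label{id3}\\
T(\rho x,x',\theta)&=T\big(x,x',(\rho^{3Jd_iq^{t-i}}\theta_i)_i\big),\label{id4}\\
Q(\mu x^{(0)},\lambda x^{(1)},\lambda'x^{(2)})&=(\mu_1\cdots\mu_J)^{d_t}\,Q(\lambda\lambda'x^{(0)},x^{(1)},x^{(2)}).\label{id5}
\end{align}
Here $\rho$ is a scalar variable, $\mu_j$ scales the $j$-th matrix, and $\lambda_{j,e},\lambda'_{j,e}$ scale the row $(j,e)$. Identity (\ref{id2}) holds because $A_{uv}\pi_u\pi_v=0$ for all vertices $u,v$, and the others follow directly from the definitions. The three classes of a $3$-coloring give three such triples $(F,Q,T)$. Their first members $F_1,F_2,F_3$ satisfy
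\begin{equation}\label{id6}
F_1+F_2+F_3=\Phi_{\mathbf 1},
\end{equation}
where $\mathbf 1$ is the all-ones function on $V(\Gamma)$. The converse holds for arbitrary polynomials.

\begin{lemma}\label{lem:ident}
If three triples $(F,Q,T)$ of polynomials over $K$ satisfy \textup{(\ref{id1})--(\ref{id6})} as formal identities, then $\Gamma$ is $3$-colorable.
\end{lemma}

\begin{proof}
Fix one triple, and let $\prod_vx_v^{n_v}$ be a monomial of $Q$, where $v$ runs over all entries of $x$. The variables form $3J$ groups, one for each matrix $x_j^{(n)}$. By (\ref{id5}), the monomial has degree $d_t$ in each group, and for each $(j,e)$ it has the same degree in the three rows $x^{(0)}_{j,e},x^{(1)}_{j,e},x^{(2)}_{j,e}$.

Let $1\le i<t$, and let $T_i(x,x')$ be the coefficient of the monomial $\theta_i$ in $T$. By (\ref{id4}), $T_i$ is homogeneous of degree $3Jd_iq^{t-i}$ in $x$. By (\ref{id3}), $T_i(x,x^{q^t})=Q^{q^{t-i}}$. So there are integers $n_v',n_v''\ge0$ with
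\[
q^{t-i}n_v=n_v'+q^tn_v'',\qquad\sum_vn_v'=3Jd_iq^{t-i}.
\]
Reducing modulo $q^t$ gives $q^{t-i}(n_v\bmod q^i)\le n_v'$, whence $\sum_v(n_v\bmod q^i)\le3Jd_i$. Within one group, the sum of the residues $n_v\bmod q^i$ is congruent to $d_i$ modulo $q^i$, so it is at least $d_i$. It therefore equals $d_i$ in every group. This is also true for $i=0$ and $i=t$. Subtracting consecutive equations, we see that for each $0\le i<t$ the $i$-th base-$q$ digits of the exponents in a group sum to $1$. In view of the equal row degrees, every monomial of $Q$ has the form
\begin{equation}\label{eq:monomial}
\prod_{n=0}^2\ \prod_{(j,i)\in\Lambda}\Big(x^{(n)}_{j,\,e_{ji},\,a^{(n)}_{ji}}\Big)^{q^i},\qquad e\in I_*^\Lambda,\quad a^{(0)},a^{(1)},a^{(2)}\in[c]^\Lambda.
\end{equation}
The substitution $\sigma_1$ maps distinct monomials of this form to distinct monomials, since the digits of the exponents of $y^{(n)}$ determine $e^{(n)}$ and $a^{(n)}$.

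Choose $a\in[c]^\Lambda$ such that $\prod v_{ji,a_{ji}}$ has a coefficient $\Delta^*\ne0$ in $\Delta$. For a vertex $u\in\{0,1\}^\Lambda$, let $f_u$ be the coefficient of $\prod(y_{j,u_{ji},a_{ji}})^{q^i}$ in $F$. Consider (\ref{eq:monomial}) with $e=((u,v),u,v)$ and all $a^{(n)}=a$. Its coefficient in $Q$ is $\Delta^*A_{uv}f_uf_v$ by (\ref{id1}), and it is $0$ by (\ref{id2}). So $\{u:f_u\ne0\}$ is independent. By (\ref{id6}), the three coefficients $f_u$ of each vertex sum to $\Delta^*$. Hence the three independent sets cover $V(\Gamma)$.
\end{proof}

\subsection{The tame labeling.}

Set $B:=3J$ and
\[
\psi(\tau):=(1,\tau,\dots,\tau^{B-1},\ 1,\tau^B,\dots,\tau^{(B-1)B})\in K^{2B}.
\]
Given a $3$-coloring, we form the following tables for each color.
\begin{description}
\item[(i)] For $P\in\{F,Q,T\}$, the \emph{value table} $w\mapsto P(w)$.
\item[(ii)] For $(P,\sigma)$ among $(F,\mathrm{id})$, $(Q,\mathrm{id})$, $(T,\mathrm{id})$, $(Q,\sigma_1)$, $(Q,\sigma_2)$, $(T,\sigma_3)$, the \emph{line table}
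\[
L(w,w',b):=\sum_{0\le i,j<B}p_{i+jB}\,b_ib_{B+j},\qquad\text{where}\quad P(\sigma(w)+\tau w')=\sum_{n<B^2}p_n\tau^n.
\]
Here $w$ and $w'$ range over the domains of $\sigma$ and $P$, and $b=(b_0,\dots,b_{2B-1})\in K^{2B}$. Thus $L$ is quadratic in $b$, and $L(w,w',\psi(\tau))=P(\sigma(w)+\tau w')$.
\item[(iii)] The \emph{product table} $\Pi(y,y'):=F(y)\otimes F(y')\in K\otimes_{\F_2}K$. We store it through the $\F_2$-linear isomorphism $K\otimes_{\F_2}K\to K^{7t\ell}$ given by $f\otimes f'\mapsto(f\cdot(f')^{2^\nu})_{0\le\nu<7t\ell}$.
\end{description}

For each table, we read off an argument from $r\in\cX$ as follows. The matrix arguments occupy disjoint sets of rows of $r_1,\dots,r_J$; at most $4\cdot48=192$ rows are needed. A matrix argument that stands for the second variable of $T$ is the $J$-th power of its rows. The coordinates of $b$ and of the $\theta$-arguments are distinct entries of $r_{J+1},\dots,r_{2J}$. Every argument is encoded by equally many $r$.

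Let $Y(r)$ consist of a constant $1$ and of the $\F_q$-coordinates of all the table entries that $r$ encodes. The coordinates of the $\nu$-th component of a product table get type $\nu\bmod\ell$, and all others get type $0$. Then $|\Sigma|=2^{O(t^2\ell^2)}$, which is polynomial in $|V(\Gamma)|=2^{tq^t}$.

\begin{lemma}\label{lem:tame}
The labeling $Y$ is tame and nowhere zero.
\end{lemma}

\begin{proof}
As functions of $r$, the value tables of $F$ and $Q$ are linear combinations of products of at most three functions (\ref{eq:basic}). So they have order at most $3c^3$. By (\ref{eq:defT}), the value table of $T$ has order at most $3c^3+c$.

The same bound holds for $P(\sigma(w)+\tau w')$ for each fixed $\tau\in K$, because each row that enters $\Delta$ is a fixed linear combination of rows of $r_j$. For the second variable of $T$ this uses $x^J+\tau(x')^J=(x+\tau^{1/J}x')^J$. By interpolation the coefficients $p_n$ obey the same bound, and so the line tables have order at most $3c^3+3c\le D$. The $\F_q$-coordinates of a function of order at most $D$ give elements of $\cP_0$.

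Finally, along $r\cdot s$ the $\nu$-th component of a product table is a $K$-linear combination of functions $P(s)P'(s)^{2^\nu}$, with monomials $P,P'$ of degree at most $D$. Its $\F_q$-coordinates lie in $\cP_{\nu\bmod\ell}$. The constant coordinate ensures $Y(r)\ne0$.
\end{proof}

\subsection{The verifier.}

We use the low-degree test in the following form.

\begin{theorem}[Arora et al.\ \cite{ALMSS}]\label{thm:ldt}
There is an absolute constant $C_0$ with the following property. Let $K$ be a finite field with $|K|\ge C_0d^3$, let $f:K^n\to K$, and let $f_{w,w'}$ be a univariate polynomial of degree at most $d$ for all $w,w'\in K^n$. If $\Pr_{w,w',\tau}[f(w+\tau w')\ne f_{w,w'}(\tau)]=\delta$, then $f$ differs from some polynomial of total degree at most $d$ on a set of density at most $C_0\delta$.
\end{theorem}

Fix distinct nonzero $\tau_1,\tau_2,\tau_3\in K$, with quadratic Lagrange polynomials $l_1,l_2,l_3$. For a line table $L$ and a random $b'\in K^{2B}$ put
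\[
\widetilde L(w,w',\tau):=\sum_{i=1}^3l_i(0)\,L(w,w',\psi(\tau)+\tau_ib').
\]
The verifier runs all of the following tests, for all colors and tables, at random values of the variables.
\begin{description}
\item[(T1)] $L(w,w',b+\tau b')=\sum_il_i(\tau)L(w,w',b+\tau_ib')$.
\item[(T2)] $\widetilde L(w,w',\tau)=P(\sigma(w)+\tau w')$.
\item[(T3)] $(\chi\otimes\chi')(\Pi(y,y'))=\chi(F(y))\,\chi'(F(y'))$, for random $\F_2$-linear maps $\chi,\chi':K\to\F_2$.
\item[(T4)] The identities (\ref{id1})--(\ref{id6}). The left sides of (\ref{id1})--(\ref{id3}) are read as $\widetilde L(w,w',0)$ from the line tables for $\sigma_1,\sigma_2,\sigma_3$, with random $w'$. The product $F(y^{(1)})F(y^{(2)})$ is read from the component $\nu=0$ of $\Pi$. The verifier computes $\Phi_A$ and $\Phi_{\mathbf 1}$ itself, and it takes all other values from the value tables.
\end{description}
Each equation in (T1), (T2) and (T4) is $\F_2$-affine in a bounded number of table entries. The verifier checks only its image under a random $\F_2$-linear map $K\to\F_2$. This takes one bit of each entry and detects a violation with probability $1/2$. Test (T3) takes three bits and detects $\Pi(y,y')\ne F(y)\otimes F(y')$ with probability at least $1/4$. So the number $k$ of bits is an absolute constant.

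To read a bit of a table entry, the verifier picks a random $r\in\cX$ that encodes the argument and queries the appropriate bit $\langle z,Y(r)\rangle$. If the same entry is needed again, it uses the same $r$. If some chosen $r$ lies outside $R$, it makes $k$ fixed queries instead and accepts.

\begin{proof}[Proof of Theorem~\ref{thm:pcp}]
A seed consists of $O(J)$ elements of $K$, and $\Phi_A$ is a sum of $4^m$ determinants. So the whole system is computable in polynomial time. Property (P1) is Lemma~\ref{lem:exp}. Property (P3) follows from Lemma~\ref{lem:tame}, since the tables of a $3$-coloring pass all tests. With probability $1-o(1)$, all the scalars $\tau,\rho,\mu_j,\lambda_{j,e},\lambda'_{j,e}$ are nonzero. Conditioned on this, each queried argument is uniform in the domain of its table. As $R$ has density $1-o(1)$ in $\cX$, property (P2) holds for large $t$.

For (P4), let $\delta_0$ be a small absolute constant, and suppose some labeling is rejected with probability less than $\delta_0$. Extend it by zero to $\cX$. For large $t$, the tests run on this extension fail with probability at most $2\delta_0$. Choosing in advance one random $r$ for each table entry does not change the distribution of a run. So we can fix these choices and obtain tables $P,L,\Pi$, otherwise arbitrary, that fail with probability at most $2\delta_0$. Each equation over $K$ in (T1), (T2) and (T4), and the equation $\Pi(y,y')=F(y)\otimes F(y')$, then fails with probability $O(\delta_0)$.

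Apply Theorem~\ref{thm:ldt} with degree $2$ to (T1), for each $(w,w')$ separately. We get polynomials $L^*_{w,w'}$ of degree at most $2$ that differ from $L(w,w',\cdot)$ on a fraction $O(\delta_0)$ of the inputs, on average over $(w,w')$. The polynomial $f_{w,w'}(\tau):=L^*_{w,w'}(\psi(\tau))$ has degree at most $d:=2B^2=18J^2$. Each $\psi(\tau)+\tau_ib'$ is uniform, so
\begin{equation}\label{eq:correct}
\Pr_{w,w',b'}\big[\widetilde L(w,w',\tau)\ne f_{w,w'}(\tau)\big]=O(\delta_0)\qquad\text{for every }\tau\in K.
\end{equation}
We have $|K|=J^7\ge C_0d^3$ for large $t$. Hence (T2) with $\sigma=\mathrm{id}$ and Theorem~\ref{thm:ldt} show that each value table $P$ differs from a polynomial $P^*$ of degree at most $d$ on a set of density $O(\delta_0)$.

Now consider any line table. For $\tau\ne0$ the point $\sigma(w)+\tau w'$ is uniform. So (T2) and (\ref{eq:correct}) give $f_{w,w'}(\tau)=P^*(\sigma(w)+\tau w')$, except with probability $O(\delta_0)+o(1)$. Both sides have degree at most $d=o(|K|)$ in $\tau$. They are therefore the same polynomial for all but a fraction $O(\delta_0)+o(1)$ of the pairs $(w,w')$. Using (\ref{eq:correct}) at $\tau=0$, we get $\widetilde L(w,w',0)=P^*(\sigma(w))$, except with probability $O(\delta_0)+o(1)$.

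Thus, except with probability $O(\delta_0)+o(1)$, all values used in (T4) agree with the polynomials $P^*$. For a small enough $\delta_0$, these polynomials satisfy each of (\ref{id1})--(\ref{id6}) at more than half of all points. The identities have degree $O(J^4)=o(|K|)$, so they hold formally by the Schwartz--Zippel lemma. By Lemma~\ref{lem:ident}, $\Gamma$ is $3$-colorable.
\end{proof}

\section{Hardness of approximation for bipartite graphs.}\label{sec:final}

\subsection{Pairs of constant density.}

As in \cite{LPV}, let $B_0(H)$ be the extended bipartite double of a graph $H$ on $n$ vertices. Both of its sides are copies of $V(H)$, and two vertices on opposite sides are joined if they are equal or adjacent in $H$. It has a perfect matching, so $\alpha(B_0(H))=n$. Its biindependent pairs are the pairs of disjoint sets in $H$ with no edge between them.

\begin{lemma}\label{lem:double}
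If $H$ is a yes-instance of $\SEP(\eps)$, then $B_0(H)$ has an $(x-\eps,1-x-\eps)$-pair for every $x\in[0,1]$. If $H$ is a no-instance, then $B_0(H)$ has no $(\eps,\eps)$-pair.
\end{lemma}

\begin{proof}
In the first case, add the small components to $A$ one by one as long as $\dens(A)\le x$, and let $B$ be the union of the remaining ones. The second statement is the definition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Apply Theorem~\ref{thm:sep} and Lemma~\ref{lem:double} with $\eps/2$ in place of $\eps$ and $x=1/2$.
\end{proof}

\begin{remark}\label{rem:exact}
Suppose $G$ has a perfect matching $\{u_iv_i:i\in[n]\}$ and $\alphabal(G)=\alpha(G)=n$. Draw an arc $i\to j$ for each edge $u_iv_j$. The maximum independent sets of $G$ are the sets $\{u_i:i\in X\}\cup\{v_j:j\notin X\}$ for which no arc leaves $X$. Some such $X$ has $n/2$ elements, so every strong component has at most $n/2$ elements. Adding strong components in reverse topological order, we reach a set $X$ with no leaving arc and $n/4\le|X|\le3n/4$. This finds a balanced independent set of size at least $\alpha(G)/2$ in polynomial time. So the loss of $\eps$ in the yes-case of Theorem~\ref{thm:main}(i) is necessary for such graphs, unless $\mathrm P=\mathrm{NP}$.
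\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Put $f(x,y):=\frac{x-a'}{1-a'}+\frac{y-b'}{1-b'}$. Maximizing $f(\dens(A),\dens(B))$ over the biindependent pairs is a maximum weight independent set problem in a bipartite graph, so it takes polynomial time. In a no-instance the maximum is less than $1$, and in a yes-instance it is at least $f(a,b)$. This settles the case $f(a,b)\ge1$.

Let $f(a,b)<1$. Choose positive rationals $a''<a'$ and $b''<b'$ such that $x:=\frac{a-a''}{1-a''}$ and $y:=\frac{b-b''}{1-b''}$ satisfy $x+y<1$. Choose $0<\eps\le1/4$ with $x+y\le1-2\eps$ and $\eps\le\min\{a'-a'',b'-b''\}$. Given an instance $H$ of $\SEP(\eps)$, copy the vertices of $B_0(H)$ as needed and add isolated vertices that make up fractions $a''$ and $b''$ of the two sides. An $(x,y)$-pair of $B_0(H)$ gives an $(a,b)$-pair of the new graph. An $(a',b')$-pair of the new graph gives an $(\eps,\eps)$-pair of $B_0(H)$. Now use Lemma~\ref{lem:double} and Theorem~\ref{thm:sep}.
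\end{proof}

\subsection{The factor \texorpdfstring{$n^{1-\eps}$}{n\^{}(1-epsilon)}.}

We take a sparse graph product of logarithmic length, derandomized by strong dispersers.

\begin{theorem}[{Zuckerman \cite[Theorem 1.9]{Zuck}}]\label{thm:disp}
For every $\delta>0$ there is $C_\delta$ such that, for every fixed sufficiently small $s>0$ and every large power of two $N$, one can compute in time polynomial in $N$ a map $f:[N]\times[D]\to[M]$ with
\[
D\le C_\delta\frac{\log N}{\log(1/s)},\qquad M=N^{\Omega(1)},
\]
and the following property: every $X\subseteq[N]$ with $|X|\ge N^\delta$ satisfies $|f(X,i)|\ge sM$ for some $i\in[D]$.
\end{theorem}

We also use explicit expanders (see, e.g., \cite{Alon}). For an absolute constant $d_0$ and all large $n_0$, one can construct in polynomial time a $d_0$-regular graph on $\Z/n_0\Z$ in which any two sets of density at least $1/6$ are joined by an edge.

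\begin{proof}[Proof of Theorem~\ref{thm:main}(ii) and (iii)]
Let $\delta:=\eps/3$, and choose $s\le1/3$ so small that $d_0^D\le N^\delta$ in Theorem~\ref{thm:disp}. By Theorem~\ref{thm:sep} and Lemma~\ref{lem:double}, $\GAP(\frac13,\frac13;\frac s2,\frac s2)$ is NP-hard for graphs $G_0$ with equal sides. Identify both sides with $\Z/n_0\Z$. Take $N$ polynomial in $n_0$, with $n_0\le M$ and $n_0\le N^\delta$. Let $W$ be the set of walks $(w_1,\dots,w_D)$ in the expander, so that $|W|\le N^{2\delta}$.

Both sides of the new graph $G$ are copies of $[N]\times W$, and thus $N\le n\le N^{1+2\delta}$. The vertex $(x,w)$ represents the set $\{f(x,i)+w_i\bmod n_0:i\in[D]\}$ on the corresponding side of $G_0$. Two vertices on opposite sides are adjacent if $G_0$ has an edge between their sets.

Let $(A,B)$ be a $(\frac13,\frac13)$-pair of $G_0$, and fix $x\in[N]$. Consider the walks $(w_1,\dots,w_j)$ with $f(x,i)+w_i\in A$ for all $i\le j$. By induction on $j$ their endpoints have density at least $1/6$, since the neighborhood of a set of density at least $1/6$ has density greater than $5/6$. So for every $x$ some vertex $(x,w)$ represents a subset of $A$, and likewise for $B$. Hence $\alphabal(G)\ge2N\ge2n^{1-\eps}$.

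Conversely, among any $N^{3\delta}$ or more vertices on one side, at least $N^\delta$ have the same walk. For some $i$ their values $f(x,i)$ cover $sM$ elements of $[M]$, and thus at least $sn_0/2$ residues. So the union of their sets has density at least $s/2$. If $G_0$ has no $(\frac s2,\frac s2)$-pair, it follows that $\alphabal(G)\le2N^{3\delta}\le2n^\eps$. This proves (ii).

In the yes-case of (ii) we have $h(G)\ge n^{1-\eps}/2$ and $g(G)\ge n^{2-2\eps}$. In the no-case every biindependent pair has $\min\{|A|,|B|\}\le n^\eps$, so $h(G)\le n^\eps$ and $g(G)\le n^{1+\eps}$. Applying (ii) with $\eps/4$ gives (iii).
\end{proof}

\section{Concluding remarks.}\label{sec:concl}

Theorem~\ref{thm:main} shows that $\alphabal(G)$, $g(G)$ and $h(G)$ have the same inapproximability exponent as the stability number of a general graph \cite{Zuck}. Unless $\mathrm P=\mathrm{NP}$, every efficiently computable upper bound on them is off by a factor $n^{1-\eps}$ on infinitely many graphs. This includes the semidefinite bounds $g_1(G)$ and $h_1(G)$ of \cite{LPV}. At constant densities, the proof of Theorem~\ref{thm:dichotomy} shows that weighted stability numbers already solve every gap problem that is not NP-hard.

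Theorem~\ref{thm:sep} also supplies the graphs that Bansal and Khot \cite{BK} obtained from their conjecture in order to study scheduling on one machine with precedence constraints. View one side of $B_0(H)$ as jobs of length $1$ and weight $0$. View the other side as jobs of length $0$ and weight $1$, each preceded by its neighbors. In a yes-instance, process the long jobs of the deleted set first and then the components one at a time. The total weighted completion time is at most $(\frac12+O(\eps))n^2$. In a no-instance fewer than $\eps n$ jobs of weight $1$ are complete at time $(1-\eps)n$, so the total is at least $(1-\eps)^2n^2$. Hence every constant factor below $2$ is NP-hard for this problem.

The exponents in our running times grow very quickly as $\eps\to0$, and we have not tried to reduce them. We also make no claim about regular graphs, to which the eigenvalue bounds of \cite{LPV} apply. It would be interesting to find the best approximation factor for $r$-regular bipartite graphs as a function of $r$. Finally, our no-instances only guarantee the existence of an edge between two large sets, so the Small Set Expansion Hypothesis itself is not addressed here.

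\appendix

\section{Proof of Lemma~\ref{lem:exp}.}\label{app:exp}

The argument follows the method of angles between subgroups from \cite{EJ,KO}. Let $\mathcal L:=\F_q+\F_qZ$ and $U_a:=\{I+fE_{a,a+1}:f\in\mathcal L\}$. The group $\mathcal G$ generated by $U_1,\dots,U_c$ acts on $R$, and thus unitarily on $\mathbb C^R$. Let $P_a$ be the orthogonal projection that averages over $U_a$. The operator in (P1) is $M:=P_1\cdots P_c$.

We first check that the action is transitive. For $a\ne b$, the set $S_{ab}:=\{f:I+fE_{a,b}\in\mathcal G\}$ is an additive group. Taking commutators gives $S_{ab}S_{bb'}\subseteq S_{ab'}$ for distinct $a,b,b'$. Since $1\in\mathcal L$, every $S_{ab}$ contains $\mathcal L$. The intersection of these sets is closed under products, so it equals $\F_q[Z]$. By the Chinese remainder theorem, $\mathcal G$ maps onto $\mathrm{SL}_c(K)^{2J}$. This group is transitive on $R$ because $192<c$.

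The projections $P_a$ and $P_b$ commute unless $b=a\pm1$. Let $b=a+1$. The commutator of $I+f'E_{a,b}$ and $I+fE_{b,b+1}$ is $I+ff'E_{a,b+1}$. These commutators generate a central subgroup of $\langle U_a,U_b\rangle$, isomorphic to the additive group of polynomials of degree at most $2$. Decompose $\mathbb C^R$ according to its characters $\chi$. On the part with $\chi=1$, the projections $P_a$ and $P_b$ commute. On a part with $\chi\ne1$, each $u=I+fE_{b,b+1}\in U_b$ satisfies
\[
P_auP_a=\chi(ff')\,P_auP_a\qquad\text{for all }f'\in\mathcal L.
\]
So $P_auP_a=0$ unless $\chi$ is trivial on $f\mathcal L$. These exceptional $f$ form a proper $\F_q$-subspace of $\mathcal L$. Averaging over $u$ gives $\|P_aP_bP_a\|\le1/q$ on this part. There we thus have $\|P_aP_b\|\le\eta:=q^{-1/2}$ and $\|P_a+P_b\|\le1+\eta$.

Put $Q_a:=I-P_a$. On the whole space we obtain $\|P_aP_b-P_bP_a\|\le2\eta$, and every nonzero eigenvalue of $Q_a+Q_b$ is at least $1-\eta$. The latter means that
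\[
Q_aQ_b+Q_bQ_a\succeq-\eta(Q_a+Q_b).
\]
For commuting pairs the left side is positive semidefinite. Summing over all pairs shows that $L:=\sum_aQ_a$ satisfies $L^2\succeq(1-2\eta)L\succeq L/2$. By transitivity, the kernel of $L$ consists of the constants. So $L\succeq I/2$ on the functions with mean zero.

Moving $P_a$ to the front of $M$ passes at most two factors that do not commute with it, so $\|Q_aM\|\le4\eta$. If $\varphi$ has mean zero, then so has $M\varphi$, and
\[
\|M\varphi\|^2\le2\sum_{a=1}^c\|Q_aM\varphi\|^2\le\frac{32c}q\|\varphi\|^2.
\]
This is (P1).\hfill\qed

\end{document}
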